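\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bla}{{\bigl\langle}}
\newcommand{\bra}{{\bigr\rangle}}
\newcommand{\less}{{\smallsetminus}}
\newcommand{\al}{{\alpha}}
\newcommand{\be}{{\beta}}
\newcommand{\om}{{\omega}}
\newcommand{\Om}{{\Omega}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
\newcommand{\si}{{\sigma}}
\newcommand{\Si}{{\Sigma}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\MS}{{\medskip}}
\newcommand{\SSS}{{\smallskip}}
\newcommand{\NI}{{\noindent}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Hamiltonian $S^1$-manifolds are strongly uniruled]
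{A short proof that Hamiltonian $S^1$-manifolds are strongly uniruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of McDuff's theorem that a closed symplectic manifold
with a nontrivial Hamiltonian circle action is uniruled. It gives more: a
nonzero two-point Gromov--Witten invariant through a point, in a class whose
area is at most the oscillation of the moment map. The proof rests on one
descendent invariant of the Borel fibration over a large projective space, and
needs no blow ups, relative invariants or Seidel representation. McDuff also
states her theorem for Hamiltonian loops that are circle actions only near a
fixed maximum. We show by an explicit example that this more general statement
is false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed symplectic manifold $(M,\om)$ is {\bf uniruled} if some genus zero
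Gromov--Witten invariant $\bla pt,a_2,\dots,a_k\bra^M_\be$ with $\be\ne0$ is
nonzero, and {\bf strongly uniruled} if this happens with $k\le3$. These are
the symplectic counterparts of being covered by rational curves; see
Hu--Li--Ruan~\cite{HLR}. A manifold with a Hamiltonian circle action is visibly
covered by holomorphic spheres, namely the orbits of the gradient lines of the
moment map. The difficulty is that other curves might cancel their contribution
to an invariant.

The main result of McDuff's paper~\cite{M} is that every Hamiltonian
$S^1$-manifold is uniruled. Her argument blows $M$ up repeatedly, inverts the
Seidel element in a quotient of the quantum homology of the blow up, and returns
to $M$ by means of relative invariants. She obtains strong uniruledness under
extra hypotheses on the isotropy or on the cohomology ring \cite[\S4]{M}, and
leaves it open in general. We know of no other proof of the theorem. Recently
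Bai--Shelukhin--Wilkins--Xu~\cite{BSWX} showed that a nontrivial Hamiltonian
action of a finite group already deforms the quantum Steenrod powers of the
point class, but they do not obtain a nonzero ordinary Gromov--Witten invariant.

We prove the following sharper form of McDuff's theorem.

\begin{thm}\label{thm:main}
Let $(M,\om)$ be a closed connected symplectic manifold with a nontrivial
Hamiltonian circle action of period $1$ and moment map $K$. Then there are
$a\in H^*(M)$ and $\be\in H_2(M;\Z)$ such that
$$
\bla pt,a\bra^M_\be\ne0,\qquad 0<\om(\be)\le K_{\max}-K_{\min}.
$$
\end{thm}

\begin{cor}\label{cor:main}
Every closed Hamiltonian $S^1$-manifold is strongly uniruled, and hence
uniruled.
\end{cor}

The idea is to count curves in the bundle
$Y_N=M\times_{S^1}S^{2N+1}\to\PP^N$. A maximum $x$ of $K$ gives a section
$\{x\}\times\PP^N$. Let $\si$ be the class of a line in this section, and
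consider the invariant $\bla\tau_d\,pt\bra_\si$, where $d$ is fixed by the
dimension. We have no control over most curves in class $\si$. However, away
from the lines in $\{x\}\times\PP^N$ the descendent class $\psi$ is nilpotent,
of an order that does not depend on $N$. For large $N$ the invariant therefore
sees only these lines, and is nonzero. On the other hand, if $M$ had no
invariant as in Theorem~\ref{thm:main}, the topological recursion relation would
let us replace each factor $\psi$ by the hyperplane class $H$ of $\PP^N$. There
are enough factors to reach $H^{N+1}=0$.

In~\cite{M} the result on circle actions is deduced from a statement about
loops. Suppose that a loop of Hamiltonian diffeomorphisms is generated by $K_t$,
and that the set where $K_t$ is maximal is a submanifold $F_{\max}$ independent
of $t$. The loop is called {\bf an effective circle action near its maximum} if,
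in suitable normal coordinates near $F_{\max}$, we have
$K_t=const-\pi\sum m_i|z_i|^2$ for positive integers $m_i$ with no common
factor. Theorem~1.1 of~\cite{M} asserts that a manifold with such a loop is
uniruled. {\it We do not prove that assertion, because it is false.}

\begin{thm}\label{thm:loop}
For each $n\ge3$ there is a closed K\"ahler manifold of real dimension $2n$ that
is not uniruled, but has a Hamiltonian loop that is an effective circle action
near its maximum. When $n=3$ one can take the one point blow up of a complex
torus.
\end{thm}

Thus \cite[Cor.~1.2]{M} holds in a stronger form, while \cite[Thm.~1.1]{M} needs
a further hypothesis, such as that the loop be a circle action on all of $M$.
Remark~\ref{rmk:gap} points to a case that is missed in the proof given there.
We make no claim about loops in dimension $4$.

\begin{rmk}\rm
(i) By Gromov's nonsqueezing argument, Theorem~\ref{thm:main} bounds the Gromov
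width of $M$ by $K_{\max}-K_{\min}$. For semifree actions on Fano manifolds,
compare Hwang--Suh~\cite{HwS}.\SSS

\NI (ii) Several ingredients are borrowed. The space $Y_1$ is Seidel's
bundle~\cite{Se}, whose invariant sections were studied by
McDuff--Tolman~\cite{MT}. The closest precedents are both in~\cite{M}:
Proposition~4.3 examines the invariant curves through a point of $F_{\max}$, and
Lemma~2.20 applies the recursion relation to a descendent section invariant.
The removal of descendents follows \cite[Thm.~4.9]{HLR}. The rotation of the
base of $Y_1$ is the symmetry used by Givental~\cite{Gi} and in the theory of
shift operators \cite{Ir,LJ}, and our nilpotence argument is an elementary case
of the localization principle~\cite{AB}. What appears to be new is the use of a
large base, together with a high power of $\psi$, to discard all the unknown
curves. No result of~\cite{M} is used.
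\end{rmk}

The proof of Theorem~\ref{thm:main} is given in \S\ref{s:main}, apart from two
statements about $Y_N$ that are proved in \S\ref{s:GW}.
Theorem~\ref{thm:loop} is proved in \S\ref{s:loop}, which can be read on its own.

\begin{rmk}[Foundations]\label{rmk:found}\rm
We use only ordinary genus zero invariants of closed symplectic manifolds. To be
definite, we define them by global Kuranishi charts \cite{AMS,HS}; for
descendents, the splitting axiom and the divisor equation in that setting see
Hirschi~\cite{Hi}. The standard facts that we quote are (\ref{eq:div}) and
(\ref{eq:TRR}), the independence of the virtual class from the choices made in
the chart, and its agreement with the fundamental class on the regular locus
(stated in \S\ref{ss:max}). We need neither equivariant virtual classes nor a
virtual localization formula.
\end{rmk}

\section{The main argument}\label{s:main}

We first recall the recursion satisfied by two-point invariants with a point
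constraint. We then describe $Y_N$, and apply the recursion once in $M$ and once
in $Y_N$. Cohomology has real coefficients. Invariants of odd total degree
vanish, so only insertions of even degree will occur.

\subsection{A recursion for descendents}

Let $Z$ be a closed connected symplectic manifold, with point class $pt$. On a
moduli space of stable maps to $Z$, let $L$ be the cotangent line of the domain
at the first marked point, and put $\psi=c_1(L)$. The insertion $\tau_j\,pt$
stands for $\psi^j\,\ev_1^*pt$. For $D\in H^2(Z)$ and $A\ne0$ the divisor
equation gives
\begin{equation}\label{eq:div}
\bla\tau_j\,pt,\dots,D\bra_A=D(A)\bla\tau_j\,pt,\dots\bra_A,\qquad
\bla a,a',D\bra_A=D(A)\bla a,a'\bra_A,
\end{equation}
where the dots are insertions without descendents. There is no correction term
in the first formula, because $pt\cup D=0$. The topological recursion relation
(see \cite[Ch.~10]{CK} and \cite[\S4]{HLR}) says that
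\begin{equation}\label{eq:TRR}
\bla\tau_{j+1}pt,a,a'\bra_A=\sum_{B+C=A,\;B\ne0}\;\sum_i\,
\bla\tau_j\,pt,e_i\bra_B\,\bla e^i,a,a'\bra_C,
\end{equation}
where $e_i$ and $e^i$ are dual bases of $H^*(Z)$. It comes from applying the
splitting axiom to the identity that expresses $\psi$ as the divisor of curves
on which a node separates the first marked point from the other two.

The terms with $C=0$ in (\ref{eq:TRR}) add up to $\bla\tau_j\,pt,aa'\bra_A$.
Taking $a'=D$ and using (\ref{eq:div}), we obtain
\begin{equation}\label{eq:rec}
D(A)\bla\tau_{j+1}pt,a\bra_A=\bla\tau_j\,pt,aD\bra_A+
\sum_{\substack{B+C=A\\ B,C\ne0}}\sum_i
D(C)\bla\tau_j\,pt,e_i\bra_B\,\bla e^i,a\bra_C .
\end{equation}
In a nonzero term of the sum, both $B$ and $C$ are represented by nonconstant
stable maps, for any tame almost complex structure.

\begin{lemma}\label{le:desc}
Suppose that $\bla pt,a\bra^M_\be=0$ for all $a$ and all $\be$ with
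$0<\om(\be)\le\ka$. Then $\bla\tau_j\,pt,a\bra^M_\be=0$ for the same $a,\be$ and
all $j\ge0$.
\end{lemma}

\begin{proof}
Use (\ref{eq:rec}) with $A=\be$ and $D=[\om]$. A nonzero term of the sum has
$0<\om(B)<\om(\be)$, so the right hand side vanishes by induction on $j$.
\end{proof}

\subsection{The Borel fibration}\label{ss:Y}

Regard $S^1$ as the unit circle in $\C$, and let $\xi$ be the vector field on
$M$ whose flow is the action of $e^{2\pi it}$. We choose the sign of $K$ so that
$\om(\xi,\cdot)=dK$, and add a constant so that $K>0$. Fix an invariant
$\om$-compatible almost complex structure $J$, and a point $x$ at which $K$ is
maximal. Then $x$ is a fixed point. If $m_1,\dots,m_n$ are the weights of the
action on $T_xM$, then $K=K_{\max}-\pi\sum m_i|z_i|^2$ in equivariant Darboux
coordinates at $x$, so all $m_i\ge0$. Since the action is nontrivial and $M$ is
connected,
$$
m:=m_1+\dots+m_n\ge1.
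$$

For $N\ge1$ let $Y_N$ be the quotient of $M\times S^{2N+1}$ by the diagonal
action, with projection $\Pi:Y_N\to\PP^N$. Let $\al$ be the standard connection
form on $S^{2N+1}$, normalized so that $d\al$ is the pullback of the
Fubini--Study form that gives lines area $1$. The closed form $\om+d(K\al)$
descends to a form $\Om$ on $Y_N$. In the splitting $TY_N=TM\oplus\ker\al$ we
have $\Om=\om\oplus K\,d\al$. Hence $\Om$ is symplectic and is compatible with
$J\oplus i$. We always use this almost complex structure, for which $\Pi$ is
holomorphic.

Let $H\in H^2(Y_N)$ be the pullback of the hyperplane class. The class $A$ of a
stable map has $H(A)\ge0$. If $H(A)=0$ the map lies in a fiber. If $H(A)=1$,
then one component of the domain, the {\bf section component}, projects
isomorphically onto a line, and the others lie in fibers. The formula for $\Om$
shows that
\begin{equation}\label{eq:area}
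\Om(A)\ge K_{\min}\quad\mbox{if $A$ is represented by a stable map and }H(A)=1.
\end{equation}

The submanifold $\{x\}\times\PP^N\subset Y_N$ is holomorphic, with normal bundle
$\bigoplus_i\Oo(m_i)$. The class $\si$ of a line in it satisfies
$$
H(\si)=1,\qquad\Om(\si)=K_{\max},\qquad c_1(\si)=N+1+m.
$$
Thus the curves in class $\si$ through a given point have expected complex
dimension
$$
d:=c_1(\si)-2=N+m-1.
$$
The next two results are proved in \S\ref{s:GW}. The first is a standard
property of fibrations, and the second is the heart of the matter.

\begin{lemma}\label{le:fib}
If $B\ne0$ and $H(B)=0$, then
$\bla\tau_j\,pt,a\bra^{Y_N}_B=\sum_\be\bla\tau_j\,pt,a|_M\bra^M_\be$, where the
sum is over the classes $\be$ of a fiber $M$ that map to $B$.
\end{lemma}

\begin{prop}\label{prop:key}
For all sufficiently large $N$ we have $\bla\tau_d\,pt\bra^{Y_N}_\si\ne0$.
\end{prop}

\subsection{Proof of the main result}

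\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails. By Lemmas~\ref{le:desc} and~\ref{le:fib},
\begin{equation}\label{eq:van}
\bla\tau_j\,pt,a\bra^{Y_N}_B=0\quad\mbox{whenever }\;H(B)=0\;\mbox{ and }\;
0<\Om(B)\le K_{\max}-K_{\min}.
\end{equation}
Apply (\ref{eq:rec}) in $Y_N$ with $A=\si$ and $D=H$. In a nonzero term of the
sum, $H(B)$ and $H(C)$ are nonnegative and add up to $1$, and $H(C)\ne0$. Hence
$H(C)=1$ and $H(B)=0$. By (\ref{eq:area}),
$$
0<\Om(B)=K_{\max}-\Om(C)\le K_{\max}-K_{\min},
$$
which contradicts (\ref{eq:van}). So the sum vanishes, and
$\bla\tau_{j+1}pt,a\bra_\si=\bla\tau_j\,pt,aH\bra_\si$ for all $j\ge0$ and all
$a$. Since $d-N=m-1\ge0$, we may use this identity $N$ times to get
$$
\bla\tau_d\,pt\bra_\si=\bla\tau_d\,pt,H\bra_\si
=\bla\tau_{d-1}pt,H^2\bra_\si=\dots=\bla\tau_{m-1}pt,H^{N+1}\bra_\si=0.
$$
For large $N$ this contradicts Proposition~\ref{prop:key}.
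\end{proof}

Corollary~\ref{cor:main} is immediate. If exactly three insertions are wanted,
add $[\om]$ and use (\ref{eq:div}).

\section{Gromov--Witten invariants of the Borel fibration}\label{s:GW}

Put $b=[1:0:\dots:0]\in\PP^N$. We identify $M$ with the fiber over $b$ by
$p\mapsto[p,(1,0,\dots,0)]$.

\subsection{Fiber classes}

\begin{proof}[Proof of Lemma~\ref{le:fib}]
A stable map $u:\Si\to Y_N$ in class $B$ lies in a fiber. Because $\Pi$ is
holomorphic, the linearized Cauchy--Riemann operator $D_u$ preserves the
vertical tangent bundle, and induces the standard operator $\bar\partial$ on the
quotient, a trivial bundle of rank $N$. As $\Si$ has genus zero, this quotient
operator is onto and its kernel consists of the constants. So $D_u$ has the same
cokernel as its vertical part, and we may build the Kuranishi chart from
inhomogeneous terms that are vertical.\footnote{In~\cite{HS} these terms take
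values in all of $TY_N$. Setting their horizontal part equal to zero restricts
the chart to the zero set of one component of the obstruction section. We have
just seen that this component is transverse to zero, so the virtual class is
unchanged.}

The solutions of the thickened equation then still project to holomorphic curves
of degree zero, and so still lie in fibers. Thus the thickened moduli space maps
to $\PP^N$, and the map is a submersion because the vertical thickened operator
is onto. Its fiber over $b$, with the restricted obstruction bundle and section,
is a Kuranishi chart for the stable maps to $M$ in the classes $\be$. Now write
the point class of $Y_N$ as $H^Nc$, where $c$ is the multiple of $[\Om]^n$ that
restricts to the point class of $M$. The class $\ev_1^*H^N$ is Poincar\'e dual
to the fiber over $b$, and on this fiber the remaining insertions restrict to
$\tau_j\,pt$ and $a|_M$.
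\end{proof}

\subsection{Curves through the maximum}\label{ss:max}

Let $\Mm_N$ be the compact space of stable maps $u:(\Si,z)\to Y_N$ in class
$\si$, with one marked point $z$, such that $u(z)$ is the point $x$ of the fiber
over $b$. Call $u$ {\bf regular} if $\Si=\PP^1$ and $D_u$ is onto when restricted
to the vector fields that vanish at $z$. Such curves are embedded, and they form
an open subset of $\Mm_N$ that is an oriented manifold of dimension $2d$. We use
the following basic property of the virtual class.\footnote{In a global
Kuranishi chart, the functional is integration against the pullback of the Thom
class of the obstruction bundle and against $\ev_1^*pt$, where $pt$ is lifted to
$H^*(Y_N,Y_N\less\{x\})$. At a regular curve the obstruction section and the
point constraint are jointly transverse, so near such a curve these classes are
Poincar\'e dual to $\Mm_N$.}\MS

\NI $(*)$ {\it The invariant $\bla\tau_d\,pt\bra_\si$ is the value on $\psi^d$ of
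a linear functional on the \v Cech cohomology $\check H^{2d}(\Mm_N)$. If
$V\subset\Mm_N$ is an open set of regular curves, then on classes coming from
$H^{2d}_c(V)$ this functional is integration over $V$.}\MS

All the spaces $\Mm_N$ are built from $\Mm_1$. Let $T$ be a second circle, acting
holomorphically on $Y_1$ by
$$
\la\cdot[p,(w_0,w_1)]=[p,(w_0,\la w_1)].
$$
{\it This action fixes the fiber over $b$ pointwise.} It therefore acts on
$\Mm_1$ and on $L$, by composition with $u$. Each unit vector $e\in\C^N$ gives a
holomorphic embedding
$$
\iota_e:Y_1\to Y_N,\qquad[p,(w_0,w_1)]\mapsto[p,(w_0,w_1e)],
$$
onto the preimage of a line through $b$. It is an isomorphism on $H_2$, since
the pair $(\PP^N,\PP^1)$ is $3$-connected. Every curve in $\Mm_N$ lies over a
unique line through $b$. Hence $(u,e)\mapsto\iota_e\circ u$ induces a continuous
bijection of compact Hausdorff spaces, and so a homeomorphism,
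\begin{equation}\label{eq:borel}
\Mm_1\times_TS^{2N-1}\;\cong\;\Mm_N,\qquad
\mbox{where }\;(\la u,e)\sim(u,\la e).
\end{equation}
It does not alter the domains of the curves, and so is compatible with $L$.

Let $s\in\Mm_1$ be the line $\{x\}\times\PP^1$. It is fixed by $T$. A section of
$Y_1$ can be written locally as $[f,w]$, where $w$ is a local lift from $\PP^1$
to $S^3$ and $f$ takes values in $M$. By the definition of the almost complex
structure, the section is holomorphic exactly when
\begin{equation}\label{eq:CR}
df-(w^*\al)\,\xi(f)\quad\mbox{is complex linear.}
\end{equation}

\begin{lemma}\label{le:U}
The point $s$ has a $T$-invariant open neighborhood $U\subset\Mm_1$, homeomorphic
to a ball, such that for every $N$ the open set
$U_N:=U\times_TS^{2N-1}\subset\Mm_N$ consists of regular curves. Moreover $U_N$
deformation retracts onto $\{s\}\times_TS^{2N-1}=\PP^{N-1}$, and $\psi$
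restricts to the hyperplane class of this $\PP^{N-1}$.
\end{lemma}

\begin{proof}
The form in (\ref{eq:CR}) vanishes for $f\equiv x$. Linearizing there, we see
that the normal part of $D_s$ is the Dolbeault operator of
$\bigoplus_i\Oo(m_i)$. The tangential part is that of $\Oo(2)$. Since
$H^1(\PP^1,\Oo(l-1))=0$ for all $l\ge0$, the curve $s$ is regular. Thus $\Mm_1$
is a smooth $T$-manifold near its fixed point $s$, and we take for $U$ a small
invariant ball of regular curves on which $T$ acts linearly. The normal bundle
of $\iota_e(Y_1)$ is $\Pi^*\Oo(1)^{\oplus(N-1)}$, so the same vanishing shows
that these curves remain regular in $Y_N$.

Now $U_N$ is a bundle of balls over $\PP^{N-1}$, which is the space of lines in
$\{x\}\times\PP^N$ through the point over $b$. The tangent lines at that point
form the tautological bundle, so $L$ restricts to $\Oo(1)$.
\end{proof}

Strictly speaking $L$ is an orbibundle. The automorphism groups of the curves in
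the compact space $\Mm_1$ have bounded order, so $L^k$ is an ordinary line bundle
when $k$ is sufficiently divisible. We consider only such $k$.

\begin{lemma}\label{le:sec}
For some $k,r\ge1$ there are $T$-invariant continuous sections
$\nu_1,\dots,\nu_r$ of $L^k\to\Mm_1$ whose common zeros all lie in $U$.
\end{lemma}

\begin{proof}
{\bf Step 1:} {\it If $u\in\Mm_1$ is fixed by $T$ and $z$ lies on the section
component, then $u=s$.}

The image of the section component is a $T$-invariant holomorphic section. Over
the affine chart centered at $b$, with coordinate $\zeta=\rho e^{i\theta}$, write
it as $[f,w]$ with $w=(1,\zeta)/\sqrt{1+\rho^2}$. Then $f(0)=x$, and invariance
means that $f$ depends only on $\rho$. Since
$w^*\al=\frac{\rho^2}{2\pi(1+\rho^2)}\,d\theta$, condition (\ref{eq:CR}) becomes
$$
\frac{df}{d\rho}=\frac{\rho}{2\pi(1+\rho^2)}\,J\xi(f).
$$
As $\xi(x)=0$, uniqueness for ordinary differential equations gives $f\equiv x$.
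So the section component is $s$, and it accounts for all the area $\Om(\si)$. Any
other components would be constant and unmarked, which stability forbids.\MS

\NI{\bf Step 2:} {\it For $u\ne s$, the stabilizer of $u$ in $T$ acts on the
fiber $L^k_u$ through a finite group.}

This is clear if the stabilizer is finite, so suppose that it is $T$. Then for
each $\la\in T$ there is an automorphism $\phi_\la$ of $(\Si,z)$ with
$\la\circ u=u\circ\phi_\la$, and $\la$ acts on $L^k_u$ through the derivative of
$\phi_\la$ at $z$. By Step 1, $z$ lies on a tree of spheres $\Si'$ that maps into
the fiber over $b$ and is attached to the section component at a node $z'$. The
map $\phi_\la$ preserves the section component and $z$, hence also $\Si'$ and
$z'$. Since $T$ fixes the fiber over $b$ pointwise, $u\circ\phi_\la=u$ on
$\Si'$. So $\phi_\la$ restricts to an automorphism of the stable map
$(\Si',z,z',u)$, and there are only finitely many of these.\MS

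\NI{\bf Step 3:} {\it Construction of the sections.}

Let $u\notin U$. By Step 2 its stabilizer acts trivially on $L^k_u$ for some $k$,
so $L^k$ has a nonzero invariant section over the orbit of $u$. Extend this
section continuously to $\Mm_1$ and average over $T$. The result is an invariant
section that is nonzero at $u$. By compactness, finitely many such sections have
no common zero on $\Mm_1\less U$. Replacing them by powers, we may assume that
they all have the same $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
The number $r$ in Lemma~\ref{le:sec} does not depend on $N$. Take any $N>r$. By
(\ref{eq:borel}) and invariance, $(\nu_1,\dots,\nu_r)$ defines a section of
$(L^k)^{\oplus r}$ over $\Mm_N$, and its zero set is a compact subset of $U_N$.
Hence the Euler class $(k\psi)^r$ of this bundle has a lift with compact support
in $U_N$. In other words, $\psi^r$ is the image of some class
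$\eta\in H^{2r}_c(U_N)$. By $(*)$,
$$
\bla\tau_d\,pt\bra_\si=\int_{U_N}\eta\,\psi^{d-r}.
$$
By Lemma~\ref{le:U}, the restriction of $\eta$ to $\PP^{N-1}$ is the $r$th power
of the hyperplane class. Since $r\le N-1$, it follows that $\eta\ne0$. By
Poincar\'e duality on the oriented $2d$-manifold $U_N$, the class $\eta$ pairs
nontrivially with $H^{2d-2r}(U_N)$. But this group is spanned by $\psi^{d-r}$,
again by Lemma~\ref{le:U}. So the integral is nonzero.
\end{proof}

\begin{rmk}\rm
The value of the invariant is not needed, but is easy to find. The normal bundle
of $\PP^{N-1}$ in $U_N$ is $\bigoplus_i\bigoplus_{l=1}^{m_i}\Oo(l)$, with one
summand for each Taylor coefficient at $b$ of a section of $\Oo(m_i)$ that
vanishes there. Dividing by its Euler class gives
$\bla\tau_d\,pt\bra_\si=1/(m_1!\cdots m_n!)$. For the standard rotation of $S^2$,
the manifold $Y_N$ is the one point blow up of $\PP^{N+1}$, and this agrees with
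the known value $\bla\tau_N\,pt\bra=1$ for lines in $\PP^{N+1}$.
\end{rmk}

\section{Loops with a fixed maximum}\label{s:loop}

The symmetry $T$ has no analog for a general Hamiltonian loop. In fact a loop
with a fixed maximum can be supported near a single symplectic sphere, and so
need not see the rest of the manifold.

Give $\PP^3$ the Fubini--Study form for which lines have area $1$, and use
homogeneous coordinates with $\sum|z_j|^2=1$. Each function $f_j=|z_j|^2$
generates a circle action of period $1$. Put $\mu=f_2+f_3$, so that
$\ell=\{\mu=0\}$ is a line.

\begin{lemma}\label{le:loop}
For each $\eps\in(0,1)$ there is a Hamiltonian loop on $\PP^3$ whose generating
function $K_t$ satisfies the following conditions:
\begin{itemize}
\item[(i)] $K_t=0$ on $\{\mu\ge\eps\}$;
\item[(ii)] $K_t=f_0-f_1$ near $\ell$;
\item[(iii)] $K_t\le1-\mu$ everywhere.
\end{itemize}
\end{lemma}

\begin{proof}
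The function $G=\frac14|z_0-z_1|^2$ Poisson commutes with $\mu$, and its time one
map exchanges $z_0$ and $z_1$. Choose a smooth function $\chi$ that equals $0$
near $0$ and $1$ near $[\eps,1]$, and let $\Psi$ be the time one map of
$\chi(\mu)G$. Then $\Psi$ preserves $\mu$, is the identity near $\ell$, and
exchanges $z_0$ and $z_1$ on $\{\mu\ge\eps\}$.

Let $g_t$ be the flow of $-f_1$ and $h_t$ the flow of $f_0\circ\Psi$. Both have
period $1$, since $h_t$ is conjugate to the flow of $f_0$. So $g_t\circ h_t$ is a
loop. It is generated by
$$
K_t=-f_1+f_0\circ\Psi\circ g_t^{-1}.
$$
The flow $g_t$ preserves every $f_j$. Thus (i) holds because $f_0\circ\Psi=f_1$
on $\{\mu\ge\eps\}$, and (ii) holds because $f_0\circ\Psi=f_0$ near $\ell$.
Finally (iii) holds because $f_1\ge0$ and $f_0\le1-\mu$, while $\Psi$ and $g_t$
preserve $\mu$.
\end{proof}

By (ii) and (iii), the maximum value of $K_t$ is $1$, and for every $t$ it is
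attained only at $[1:0:0:0]$. Near this point
$$
K_t=1-2f_1-f_2-f_3.
$$
So the loop is an effective circle action near its maximum, with weights
$(2,1,1)$.

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Let $X$ be the blow up at one point of a complex torus of complex dimension $3$,
with exceptional divisor $E\cong\PP^2$. Let $C\subset E$ be a smooth conic, and
scale a K\"ahler form on $X$ so that $C$ has area $1$. The normal bundle of $C$
in $E$ has degree $4$, and $E\cdot C=-2$. So the normal bundle of $C$ in $X$ has
degree $2$, as does that of $\ell$ in $\PP^3$.

Symplectic vector bundles over $S^2$ are classified by rank and degree. Hence, by
Weinstein's symplectic neighborhood theorem \cite[Ch.~3]{MS}, the set
$\{\mu<2\eps\}\subset\PP^3$ is symplectomorphic to a neighborhood of $C$ in $X$
when $\eps$ is small. Transfer the function $K_t$ of Lemma~\ref{le:loop} to this
neighborhood and extend it by zero. It generates a Hamiltonian loop on $X$. Its
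maximum is still attained at a single point, near which the loop is the circle
action with weights $(2,1,1)$.

On the other hand, a holomorphic map from $\PP^1$ to a complex torus is constant.
So every nonconstant genus zero stable map to $X$ has image in $E$. Placing the
point constraint outside $E$, we see that all invariants
$\bla pt,a_2,\dots,a_k\bra^X_\be$ with $\be\ne0$ vanish. Thus $X$ is not
uniruled.

For $n>3$, take the product of $X$ with a complex torus of complex dimension
$n-3$, and let the loop act on the first factor. The same reasoning applies.
\end{proof}

\begin{rmk}\label{rmk:gap}\rm
(i) It would not help to require a fixed minimum as well. The function $K_t$
above is at least $-f_1$, so it attains its minimum $-1$ only at $[0:1:0:0]$, and
there too the loop is an effective circle action.\SSS

\NI (ii) We indicate a case that is missed in~\cite{M}, using the notation of
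that paper. Corollary~3.12 computes $\bla\tau_1pt\bra^{P'}_\si$ by degenerating
$P'$, and discards every term in which the piece $W$ carries the section class.
The justification is the dimension count in Lemma~3.11(i), which leads to the
equation $(d-r)n+\delta_b+r=0$. This is shown to be impossible when $d\ge r\ge1$.
But it has the solution $d=r=\delta_b=0$, which corresponds to curves lying
entirely in $W$, and by Remark~2.16(i) their class is the very class $\si$ to
which the corollary is applied. Our proofs do not depend on this observation.
\end{rmk}

\end{document}
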